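\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{setup}[theorem]{Set-up}

\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\length}{length}

\title[Search bounds for rationally connected varieties]{Linear search bounds for rationally connected varieties over function fields}
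\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a quantitative form of the Graber--Harris--Starr theorem. Let $K$ be the function field of a curve of genus $g$ over an algebraically closed field of characteristic zero, and let $X\subset \P^N_K$ be a rationally connected variety, with arbitrary singularities, of height $h(X)$. We show that:
\begin{enumerate}
\item the $K$-points of height at most $C(h(X)+g)$ are Zariski dense in $X$, where $C$ depends only on the dimension and the degree of $X$;
\item the same holds with the bound $C\,h(X)^2$, which does not involve the field;
\item both bounds have the optimal order of growth, already for conics.
\end{enumerate}
This solves the problem of polynomial search bounds for rationally connected varieties over these fields.

We also prove weak approximation at places of good reduction with a linear height bound, and we determine the order of growth of the smallest lift of a curve of large degree along a rationally connected fibration over a surface.
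\end{abstract}

\maketitle

\section{Introduction}

\begin{center}
\emph{The constant field $k$ is algebraically closed, and its characteristic is zero.}
\end{center}

\subsection{Motivation}
A \emph{search bound} for a class of varieties is an upper bound for the height of the smallest rational point, when there is one, in terms of the height of the variety; see \cite{Mas}. The model is Cassels' theorem that an isotropic integral quadratic form has a zero of size polynomial in its coefficients \cite{Cas}. Over number fields, extending this to Fano or rationally connected varieties is an open problem, even for cubic surfaces. We refer to \cite{EJ} for that case, and to \cite{BDE} for cubic forms in many variables.

This paper concerns the same problem over the function field $K$ of a smooth projective curve $B$ of genus $g$ over $k$. Here the logarithmic height $h(x)$ of a point $x\in \P^N(K)$ is the degree of the corresponding morphism $B\to\P^N$, and the height $h(X)$ of a subvariety is the height of its Chow form. A polynomial search bound is therefore a bound for $h(x)$ which is linear in $h(X)$.

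For a rationally connected $K$-variety $X$ the qualitative theory is well known. There is a rational point by Graber--Harris--Starr \cite{GHS}, and the rational points are then dense by Koll\'ar--Miyaoka--Mori \cite{KMM}. If $X$ is smooth, they approximate arbitrary jets at places of good reduction by Hassett--Tschinkel \cite{HT}. These statements leave three questions open.

\begin{enumerate}
\item Does every rationally connected variety of given dimension and degree have a point whose height is linear in $h(X)$? Are such points dense?

The cases known to us are the following.
\begin{itemize}
\item For intersections of hypersurfaces whose degrees add up to at most $N$, the existence of such a point follows from the count of coefficients in the Tsen--Lang theorem \cite{Lang}. For quadrics see also \cite{Pre}.
\item For ruled surfaces and bundles of flag varieties there are the bounds of Nagata \cite{Nag} and Holla--Narasimhan \cite{HN}.
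\item If $X$ has a smooth projective model with relatively ample anticanonical class, then \cite{GHS} and bend-and-break give a section of relative anticanonical degree at most $g\dim X$. Sections of Fano fibrations are studied systematically in \cite{LRT}.
\end{itemize}
Each of these arguments needs special equations or positivity of the anticanonical class. A general rationally connected variety has neither.

\item How large must a rational point be in order to match prescribed jets?

\item How must such bounds depend on the field $K$?
\end{enumerate}
We answer all three, up to multiplicative constants.

\subsection{Points of small height}

\begin{theorem}[= Theorem \ref{thm:small}]\label{thmintro:small}
For all positive integers $n$ and $d$ there is a constant $C=C(n,d)$ with the following property. Let $K$ be the function field of a curve of genus $g$ over $k$, and let $X\subset\P^N_K$ be a rationally connected variety of dimension $n$ and degree $d$. Then the points $x\in X(K)$ such that
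$$
h(x)\le C\Big(h(X)+\min\big\{g,\,h(X)^2\big\}\Big)
$$
are Zariski dense in $X$.
\end{theorem}

The variety $X$ may be singular, and nothing is assumed about its reductions. The constant does not depend on $K$ or on $N$. Both terms of the minimum have the correct order of growth, as the next example shows.

\begin{example}\label{exintro:conic}
Let $B\subset\P^1\times\P^1$ be a smooth curve of bidegree $(\alpha,\beta)$ with $\alpha,\beta\ge1$, and let $s,t\in K$ be the two coordinate functions. The conic
$$
X=\{x_0^2+s\,x_1^2+t\,x_2^2=0\}
$$
has height at most $\alpha+\beta$. By Corollary \ref{cor:conic}, each of its $K$-points has height at least $g/4=(\alpha-1)(\beta-1)/4$.
\end{example}

\begin{remark}
We comment on the strength of Theorem \ref{thmintro:small}.
\begin{itemize}
\item Taking $\alpha=\beta$ in Example \ref{exintro:conic} rules out any bound of the form $C\,h(X)+o(g)$, and any bound of the form $o(h(X)^2)$. Varying the ratio $\alpha/\beta$ shows that the order of growth is attained throughout the range in which $g$ lies between $h(X)$ and $h(X)^2$, up to constants.
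\item The constant comes from noetherian induction, and we do not give a value for it.
\item The proof deforms curves over $k$. It gives no information over number fields or over finite constant fields.
\end{itemize}
\end{remark}

\begin{question}
For fixed $n$, can $C(n,d)$ be chosen polynomial in $d$?
\end{question}

\subsubsection{Methods of proof}
A Weil restriction reduces the existence of one small point to the following problem. We are given a fixed rationally connected fibration $Z\to\P^m$, and we must lift a morphism $u\colon B\to\P^m$ of degree $h$ to a morphism of degree $O(h+g)$. We move $u$ by a one-parameter group of projective transformations. In the limit $B$ is contracted to a point, and $h$ lines through that point appear. Lines form a bounded family, so the qualitative theorem of \cite{GHS} lifts them with bounded degree. We lift the contracted curve at a cost $O(g)$, in such a way that the whole configuration is unobstructed. A general translate of $u$ then has a small lift, and so does $u$, by specialization. This is Section \ref{S:lines}. Degenerations of curves in the base were used by Graber--Harris--Mazur--Starr \cite{GHMS} to prove the converse of \cite{GHS}.

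After the specialization we have no control over the position of the point. To move it, we bound the number of blow-ups needed in N\'eron's smoothening process \cite[Chapter 3]{BLR} in terms of heights, and then we attach rational curves. This is Section \ref{S:combs}. The comb constructions there are counted versions of those in \cite{KMM,GHS,HT}. The relation between approximating jets and joining them by rational curves is also the subject of \cite{RS}.

The lower bounds in Section \ref{S:lower} rest on the method of Reider and Lazarsfeld, which studies pencils on a curve through unstable rank two bundles on an ambient surface; see \cite{Laz}.

\subsection{Weak approximation with bounded height}
Theorem \ref{thmintro:small} is deduced from the following statement about smooth families.

\begin{theorem}[= Theorem \ref{thm:family}]\label{thmintro:family}
Let $M\subset\P^r$ be a locally closed reduced subscheme. Let $\cX\subset M\times\P^N$ be a closed subscheme which is smooth over $M$, with rationally connected fibers of dimension $n$. Then there is a constant $C$ with the following property.

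Let $B$ be a curve of genus $g$, let $u\in M(K)$, let $D$ be an effective divisor supported on $u^{-1}(M)\subset B$, and let $\gamma\colon D\to\cX$ be a lift of $u|_D$. Then the points $x\in\cX_u(K)$ which agree with $\gamma$ on $D$ and satisfy
$$
h(x)\le C\big(h(u)+g+\deg D\big)
$$
are Zariski dense in $\cX_u$.
\end{theorem}

The divisor $D$ may be non-reduced, so this is a uniform version of the main theorem of \cite{HT}. The term $\deg D$ is needed, because rational functions of degree $t$ on $\P^1$ depend on only $2t+1$ parameters.

\subsection{Consequences for rationally connected fibrations}
In geometric terms, our bounds measure the cost of lifting a curve from the base of a fibration.

\begin{corollary}[= Corollary \ref{cor:lifting}]
Let $f\colon Z\to M$ be a surjective morphism of embedded projective varieties, with $M$ smooth and with rationally connected generic fiber.
\begin{enumerate}
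\item {\scshape [Lifting]} There is a constant $C$ such that every morphism $u\colon B\to M$ from a curve of genus $g$ has a lift $B\to Z$ of degree at most $C(\deg u+g)$.
\item {\scshape [Dichotomy]} Assume that $\dim M=2$. For a smooth curve $B\in|\O_M(\delta)|$, let $\ell(B)$ be the least degree of a lift of $B$. If $f$ has a rational section, then $\ell(B)=O(\delta)$. Otherwise there are $c_1,c_2>0$ such that $c_1\delta^2\le \ell(B)\le c_2\delta^2$ for all large $\delta$ and all such $B$.
\end{enumerate}
\end{corollary}

\section{Notation and preliminary results}\label{S:notation}

\textbf{Curves and heights.} A \emph{variety} is geometrically integral. Unless we say otherwise, a \emph{curve} $B$ is smooth, projective and connected over $k$; its genus is $g$ and its function field is $K$. We identify a point $x\in\P^N(K)$ with a morphism $x\colon B\to\P^N$, and we set $h(x)=\deg x^*\O(1)$. On a product of projective spaces we add the heights of the components. For a constructible set $V$, the set $V(K)$ consists of the morphisms which send the generic point of $B$ into $V$.

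The height $h(X)$ of a closed subvariety $X\subset\P^N_K$ is the height of the vector of coefficients of its Chow form. For a hypersurface this is the height of its equation. We use the standard fact that, in characteristic zero, a subvariety is defined over the residue field of its Chow point.

\medskip

\textbf{Rational curves.} A projective variety over a field of characteristic zero is \emph{rationally connected} if, over an uncountable algebraically closed extension, two general points lie on an irreducible rational curve. This is a birational property. It is open and closed in smooth projective families \cite[IV.3.11]{Kol}.

A morphism $R\colon\P^1\to Y$ to a smooth variety is \emph{very free} if $H^1(R^*T_Y(-2))=0$. If $Y$ is smooth, projective and rationally connected over $k$, then for all $y,y'\in Y(k)$ there is a very free $R$ with $R(0)=y$ and $R(\infty)=y'$ \cite[IV.3.9]{Kol}. For $y=y'$, compose a very free curve through $y$ with a cover of $\P^1$. We say that $R$ \emph{joins} $y$ to $y'$.

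\medskip

\textbf{Sections.} For a smooth morphism $W\to B$ and a section $\sigma$, we write $\cN_\sigma=\sigma^*T_{W/B}$. For a line bundle $H$ on $W$ we write $H\cdot\sigma=\deg\sigma^*H$.

\begin{theorem}[{\cite[Theorems 1.1 and 1.2]{GHS}}]\label{thm:GHS}
A rationally connected projective variety over the function field of a curve over $k$ has a rational point.
\end{theorem}

\subsection{Comparison of heights}

\begin{lemma}\label{lem:height}
Let $V\subset\P^r\times\P^s$ be a constructible set such that the first projection is injective on $V(k)$. Then there is a constant $C$ such that $h(q)\le C\,h(p)$ for every curve $B$ and every $(p,q)\in V(K)$. In particular, this applies to the graph of a morphism of quasi-projective varieties.
\end{lemma}

\begin{proof}
In characteristic zero, an injective morphism of varieties is birational onto its image. By noetherian induction, $V$ is thus a finite union of locally closed pieces, on each of which $q=(G_0(p):\dots:G_s(p))$ for some forms $G_i$ of a common degree. On such a piece $h(q)\le(\deg G_i)\,h(p)$.
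\end{proof}

\subsection{Deformations of sections}
The following lemma is standard; compare \cite[II.1.7]{Kol}.

\begin{lemma}\label{lem:deform}
Let $T$ be a $k$-scheme of finite type, and let $\cC\to T$ be flat and projective. Let $\Sigma\subset\cC$ be a closed subscheme which is finite and flat over $T$. Let $Z\to\cC$ be smooth and quasi-projective, with a section $\gamma$ over $\Sigma$. Then the sections of $Z\to\cC$ extending $\gamma$ are parametrized by a $T$-scheme locally of finite type. This scheme is smooth over $T$ at every section $\tau\colon\cC_t\to Z$ such that
$$
H^1\big(\cC_t,\tau^*T_{Z/\cC}\otimes\cI_{\Sigma_t}\big)=0.
$$
\end{lemma}

\begin{proof}
The parameter space is locally closed in the relative Hilbert scheme of $Z$. Across a small extension of Artin rings, a section extends locally on $\cC_t$, compatibly with $\gamma$, because $Z\to\cC$ is smooth. By flatness, the local extensions form a torsor under $\tau^*T_{Z/\cC}\otimes\cI_{\Sigma_t}$. This torsor is trivial by assumption.
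\end{proof}

\begin{lemma}\label{lem:e}
Let $\cX\to M$ be a smooth projective morphism with rationally connected fibers, where $M$ is of finite type over $k$. Let $H$ be a line bundle on $\cX$. Then there is an integer $e\ge0$ such that any two points of any closed fiber are joined by a very free curve of $H$-degree at most $e$ in that fiber.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:deform} with $T=\cX\times_M\cX$, $\cC=\P^1\times T$ and $\Sigma=\{0,\infty\}\times T$. It shows that the pairs joined by a very free curve of degree at most $e$ form an open subset of $T$. These open sets increase with $e$ and cover the noetherian scheme $T$.
\end{proof}

We also use the following description of normal bundles \cite[Lemma 2.6]{GHS}. Let $\Gamma$ be a nodal projective curve in a smooth variety, and let $\Gamma_0$ be a smooth component. Then $\cN_\Gamma|_{\Gamma_0}$ is the sheaf of rational sections of $\cN_{\Gamma_0}$ with at most simple poles at the nodes, in the directions of the other branches. A first order deformation of $\Gamma$ smooths a node on $\Gamma_0$ exactly when the corresponding section has a pole there.

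\section{Moving a section at linear cost}\label{S:combs}

The first two results of this section hold in the following situation.

\begin{setup}\label{setup}
Let $W$ be a variety and $W\to B$ a smooth quasi-projective morphism of relative dimension $n$. Let $H$ be a line bundle on $W$, let $B^\circ\subset B$ be a dense open set, and let $e\ge0$. Assume that the fibers over $B^\circ$ are projective varieties, and that any two points of such a fiber are joined in it by a very free curve of $H$-degree at most $e$.
\end{setup}

\subsection{Prescribing jets}

\begin{proposition}[Approximation from an unobstructed section]\label{prop:jets}
In Set-up \ref{setup}, let $\sigma$ be a section with $H^1(\cN_\sigma)=0$. Let $D$ be an effective divisor supported on $B^\circ$, and let $\gamma\colon D\to W$ be a section over $D$. Then there is a section $\sigma'$ such that
$$
\sigma'|_D=\gamma,\qquad H^1\big(\cN_{\sigma'}(-D)\big)=0,\qquad H\cdot\sigma'\le H\cdot\sigma+e(\deg D+2g).
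$$
\end{proposition}

\begin{proof}
We may assume that $D\neq0$. Add $2g$ new points of $B^\circ$ to $D$, and extend $\gamma$ to them arbitrarily. It is then enough to prove the statement when $\O_B(D)$ is globally generated, with the bound $H\cdot\sigma+e\deg D$.

Let $s\in H^0(\O_B(D))$ have divisor $D$, and let $s'$ be a section with no zero on $D$. On $\P^1$ put $0=(1:0)$ and $\infty=(0:1)$. Define
$$
\cC=\{s\,z_1=\varepsilon\, s' z_0\}\subset B\times\P^1\times\bA^1,\qquad \Sigma=D\times\{\infty\}\times\bA^1\subset\cC,
$$
where $\varepsilon$ is the coordinate on $\bA^1$. Both schemes are flat over $\bA^1$. For $\varepsilon\ne0$ the fiber $\cC_\varepsilon$ is the graph of $\varepsilon s'/s$, so $(\cC_\varepsilon,\Sigma_\varepsilon)\cong(B,D)$. The fiber $\cC_0$ is the scheme-theoretic union of $B\times\{0\}$ and $D\times\P^1$, which meet along $D\times\{0\}$.

For each point $b$ of $D$, choose a very free curve $R_b$ of degree at most $e$ joining $\sigma(b)$ to $\gamma(b)$. By Lemma \ref{lem:deform} with $T=D$, these curves extend to a morphism $R\colon D\times\P^1\to W$ over $B$ which equals $\sigma$ on $D\times\{0\}$ and $\gamma$ on $D\times\{\infty\}$. Then $\sigma$ and $R$ glue to a $B$-morphism $\tau\colon\cC_0\to W$. Restriction to $B\times\{0\}$ gives an exact sequence
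$$
0\to R^*T_{W/B}\otimes\O_{\P^1}(-2)\to\tau^*T_{W/B}\otimes\cI_{\Sigma_0}\to\cN_\sigma\to0.
$$
The left term is an iterated extension of the sheaves $R_b^*T_{W_b}(-2)$. Hence both outer terms have $H^1=0$, and so does the middle one.

By Lemma \ref{lem:deform}, applied to $W\times_B\cC\to\cC$, the morphism $\tau$ extends over an \'etale neighborhood of $0\in\bA^1$ and stays equal to $\gamma$ on $\Sigma$. Its restriction to a general fiber is a section $\sigma'$ with $\sigma'|_D=\gamma$. The vanishing of $H^1(\cN_{\sigma'}(-D))$ follows from semicontinuity. Finally, degrees are constant in flat families, so
$$
H\cdot\sigma'=\deg\tau^*H=H\cdot\sigma+\sum_b\mult_b(D)\,(H\cdot R_b)\le H\cdot\sigma+e\deg D. \qedhere
$$
\end{proof}

\subsection{Removing obstructions}

\begin{proposition}[Cost of an unobstructed section]\label{prop:free}
In Set-up \ref{setup}, let $\sigma$ be a section. Let $\cL$ be a line bundle on $B$ such that $H^0(\cL)\ne0$ and $\cN_\sigma\otimes\cL$ is generically generated by global sections. Then there is a section $\sigma'$ such that
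$$
H^1(\cN_{\sigma'})=0,\qquad H\cdot\sigma'\le H\cdot\sigma+e(n+1)(\deg\cL+2g).
$$
\end{proposition}

\begin{proof}
Put $q=\deg\cL+2g$. If $q=0$, then $\cN_\sigma$ is a generically generated bundle on $\P^1$, and we take $\sigma'=\sigma$. Assume now that $q>0$.

In order to have embedded curves we work in $W^+=W\times\P^1$. The section $\Gamma_0=(\sigma,0)$ has normal bundle $\cN=\cN_\sigma\oplus\O_B$. By assumption there is an inclusion
\begin{equation}\label{eq:summands}
(\cL^{-1})^{\oplus(n+1)}\hookrightarrow\cN
\end{equation}
with torsion cokernel. Choose $(n+1)q$ distinct points $b_i\in B^\circ$ at which \eqref{eq:summands} is an isomorphism.

For a collection $\ell$ of lines $\ell_i\subset\cN|_{b_i}$, let $\cN(\ell)$ be the sheaf of rational sections of $\cN$ with at most simple poles at the $b_i$, in the directions $\ell_i$. We claim that for general $\ell$ we have
\begin{equation}\label{eq:modification}
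H^1\big(\cN(\ell)(-b_i)\big)=0\quad\text{for every } i.
\end{equation}
By semicontinuity it is enough to find one such $\ell$. Divide the points into $n+1$ groups of size $q$, and on the $j$-th group take the fibers of the $j$-th summand of \eqref{eq:summands}. Then $\cN(\ell)$ contains, with torsion quotient, a direct sum of line bundles of degree $2g$. This gives \eqref{eq:modification}.

For each $i$, choose a very free curve $R_i\colon\P^1\to W_{b_i}$ of degree at most $e$ with $R_i(0)=\sigma(b_i)$. Apply Lemma \ref{lem:deform} with $\Sigma$ the first order neighborhood of $0$. It shows that, after deforming $R_i$, we may take its derivative at $0$ to be a general tangent vector at $\sigma(b_i)$. The graph $\Gamma_i\subset W_{b_i}\times\P^1$ of $R_i$ is a smooth rational curve. It meets $\Gamma_0$ in one point, where its tangent line $\ell_i$ is general in $\cN|_{b_i}$. So we may assume that \eqref{eq:modification} holds for these lines.

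Consider the nodal curve $\Gamma=\Gamma_0\cup\bigcup_i\Gamma_i$ and the exact sequence
$$
0\to\bigoplus_{i\ge1}\cN_\Gamma|_{\Gamma_i}(-1)\to\cN_\Gamma\to\cN(\ell)\to0.
$$
The normal bundle of $\Gamma_i$ in $W^+$ is an extension of $\O_{\P^1}$ by $R_i^*T_{W_{b_i}}$, and $\cN_\Gamma|_{\Gamma_i}$ contains it with torsion quotient. Hence the left term has $H^1=0$. It follows that $H^1(\cN_\Gamma)=0$ and that $H^0(\cN_\Gamma)\to H^0(\cN(\ell))$ is surjective. By \eqref{eq:modification}, the bundle $\cN(\ell)$ is globally generated at each $b_i$. A general section of $\cN_\Gamma$ therefore smooths all the nodes to first order.

The Hilbert scheme of $W^+$ is smooth at $\Gamma$. So a general deformation $\Gamma'$ of $\Gamma$ is smooth and connected, and $H^1(\cN_{\Gamma'})=0$. It has degree one over $B$, so it is a section $(\sigma',\varphi)$ of $W^+\to B$. The bundle $\cN_{\sigma'}$ is a direct summand of $\cN_{\Gamma'}$, and $H\cdot\sigma'=H\cdot\sigma+\sum_iH\cdot R_i$. This proves both assertions.
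\end{proof}

\subsection{Smoothening along a point}
A rational point may pass through singular points of the bad fibers. The next lemma is N\'eron's smoothening for a single point, with a bound on its effect on the normal bundle.

\begin{lemma}[Smoothening with a height bound]\label{lem:neron}
Let $M\subset\P^r$ be locally closed and reduced. Let $\cX\subset M\times\P^N$ be smooth over $M$, with connected fibers of dimension $n$, and cut out as a scheme by forms of bidegree $(d_1,d_2)$. Let $u\in M(K)$ and $x\in\cX_u(K)$, and put $B^\circ=u^{-1}(M)$.

Then there are a variety $W$, smooth and quasi-projective over $B$, and a $B$-morphism $W\to B\times\P^N$, such that:
\begin{enumerate}
\item over $B^\circ$ this morphism identifies $W$ with $B^\circ\times_M\cX$;
\item the point $x$ extends to a section $\sigma$ of $W\to B$;
\item $\cN_\sigma\otimes\cL$ is generically generated by global sections, for some line bundle $\cL$ with $H^0(\cL)\neq0$ and
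$$
\deg\cL\le2N\big(d_1h(u)+d_2h(x)\big).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Write $X=\cX_u$, $c=N-n$, $T=x^*T_{\P^N}$ and $\cA=u^*\O(d_1)\otimes x^*\O(d_2)$. Choose $c$ of the defining forms, say $F_1,\dots,F_c$, whose differentials on $\P^N_K$ are independent at $x$. They vanish along the graph of $x$, so their differentials define a generically surjective map
$$
dF\colon T\to\cA^{\oplus c}.
$$
The generic fiber of its kernel is $T_xX$. Let $\lambda_b$ be the length of its cokernel at $b\in B$. The bundle $T$ is globally generated, so the image of $dF$ has non-negative degree. Therefore the divisor $\Delta=\sum_{b\notin B^\circ}\lambda_b\, b$ satisfies
\begin{equation}\label{eq:defect}
\deg\Delta\le\sum_b\lambda_b\le c\deg\cA.
\end{equation}

Blow up $B\times\P^N$ along the graph of $x|_\Delta$. Let $P$ be the open set of the blow-up on which the exceptional ideal is generated by a local equation of $\Delta$. Away from $\Delta$ we have changed nothing. Near a point $b\notin B^\circ$, let $t$ be a uniformizer, and let $y_1,\dots,y_N$ be affine coordinates over $\O_{B,b}$ in which $x$ is the origin. Then $P$ has an affine chart with coordinates $y_i'=y_i/t^{\lambda_b}$. Thus $P$ is smooth over $B$, and $x$ lifts to a section $\sigma$ with $\sigma^*T_{P/B}=T(-\Delta)$.

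We claim that the closure $\overline X$ of $X$ in $P$ is smooth over $B$ along $\sigma$. Over $B^\circ$ it equals $B^\circ\times_M\cX$, so we only need to consider a point $b\notin B^\circ$. Put $dF$ in Smith normal form by $\O_{B,b}$-linear changes of the coordinates and of the equations. The equations become
$$
F_i=t^{a_i}y_i+(\text{terms of degree at least two in } y),\qquad 0\le a_i\le\lambda_b.
$$
Hence $F_i'=t^{-a_i-\lambda_b}F_i$ is a polynomial in $y'$ over $\O_{B,b}$, with no constant term and with linear part $y_i'$. The scheme $\{F'_1=\dots=F'_c=0\}$ is therefore smooth over $B$ at $\sigma(b)$, and its local ring there is regular of dimension $n+1$. It contains $\overline X$, which has dimension $n+1$ and passes through $\sigma(b)$. So the two schemes agree near $\sigma(b)$, and the claim follows.

Let $W$ be the smooth locus of $\overline X\to B$. Then (1) and (2) hold. The bundle $\cN_\sigma$ is the subbundle of $T(-\Delta)$ with generic fiber $T_xX$, that is, $\cN_\sigma=(\ker dF)(-\Delta)$. Contraction with $dF_1\wedge\dots\wedge dF_c$ gives a generically surjective map
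$$
\textstyle\bigwedge^{c+1}T\to(\ker dF)\otimes\cA^{\otimes c},
$$
whose source is globally generated. Since $\cA$ is globally generated too, (3) holds for $\cL=\cA^{\otimes c}(\Delta)$ by \eqref{eq:defect}.
\end{proof}

\section{Degeneration to a cone of lines}\label{S:lines}

In this section we produce one point of small height. We first treat fibrations over a projective space.

\subsection{Fibrations over projective space}
Let $Z$ be a smooth projective variety with a very ample line bundle $H$. Let $f\colon Z\to\P^m$, with $m\ge1$, be a surjective morphism with rationally connected generic fiber. Let $Z^{\mathrm{sm}}\subset Z$ be the open set where $f$ is smooth, and let $T_f$ be the relative tangent bundle on it. Fix a dense open set $U\subset\P^m$ over which $f$ is smooth with rationally connected fibers. Let $e$ be the integer given by Lemma \ref{lem:e} for $f^{-1}(U)\to U$.

\begin{lemma}[Lifting lines]\label{lem:lines}
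There are an integer $a\geq 0$ and a dense open set $\Omega\subset U\times U$, disjoint from the diagonal, with the following property. For every $(o,p)\in\Omega(k)$ and every closed point $z\in f^{-1}(o)$, the line $L$ through $o$ and $p$ has a lift $\tau\colon L\to Z^{\mathrm{sm}}$ such that
$$
\tau(o)=z,\qquad H^1\big(\tau^*T_f(-o)\big)=0,\qquad H\cdot\tau\le a.
$$
\end{lemma}

\begin{proof}
The variety of pairs $(z,L)$ with $f(z)\in L$ is a $\P^{m-1}$-bundle over $Z$, so it is smooth. By generic smoothness of its projection to the Grassmannian, $f$ is transverse to a general line. Choose $\Omega$ so that $f$ is transverse to the line spanned by each pair in $\Omega$.

Let $L$ be such a line. It has a lift to $Z$ by Theorem \ref{thm:GHS}. At each point of this lift the image of $df$ contains the tangent space of $L$. By transversality $df$ is surjective there, so the lift lies in $Z^{\mathrm{sm}}$. Now $W=Z^{\mathrm{sm}}\times_{\P^m}L\to L$ is as in Set-up \ref{setup}, with $B^\circ=L\cap U$. Apply Proposition \ref{prop:free} with any sufficiently positive $\cL$, and then Proposition \ref{prop:jets} with $D=o$. We obtain a lift with the first two properties.

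It remains to bound the degree. Let $I$ be the variety of triples $(o,p,z)$ as in the statement. By Lemma \ref{lem:deform} with $T=I$, the triples which admit a lift with all three properties form an open set $I_a\subset I$. These sets increase with $a$, and we have just shown that they cover $I$. Hence $I_a=I$ for some $a$.
\end{proof}

Let $U'\subset U$ be the image of $\Omega$ under the second projection. It is a dense open set.

\begin{proposition}[Lifting curves]\label{prop:lift}
Every morphism $u\colon B\to\P^m$ whose image meets $U'$ has a lift $v\colon B\to Z$ with
$$
H\cdot v\le a\,h(u)+2e\,g.
$$
\end{proposition}

\begin{proof}
Put $h=h(u)$. If $h=0$ we take a constant lift, so assume that $h>0$.

\emph{Step 1: the degeneration.} A general hyperplane pulls back to a reduced divisor $b_1+\dots+b_h$ with $u(b_i)\in U'$ for all $i$. A general point $o\in\P^m$ lies outside this hyperplane and satisfies $(o,u(b_i))\in\Omega$ for all $i$. Choose coordinates in which the hyperplane is $\{X_0=0\}$ and $o=(1:0:\dots:0)$. Write $u=(s_0:\dots:s_m)$ with $s_j\in H^0(u^*\O(1))$, and consider the rational map
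$$
B\times\bA^1\dashrightarrow\P^m,\qquad(b,\varepsilon)\mapsto u_\varepsilon(b)=\big(s_0(b):\varepsilon s_1(b):\dots:\varepsilon s_m(b)\big).
$$
Its base ideal is $(s_0,\varepsilon)$, which is the ideal of the reduced points $(b_i,0)$. Let $\cC$ be the blow-up of these points. We get a morphism $\cC\to\P^m$, and $\cC\to\bA^1$ is flat and projective.

The fiber $\cC_0$ is the reduced nodal curve $B\cup E_1\cup\dots\cup E_h$, where $E_i$ is attached to $B$ at $b_i$. The component $B$ is contracted to $o$. The component $E_i$ maps isomorphically to the line through $o$ and $u(b_i)$.

\emph{Step 2: lifting the special fiber.} There is a morphism $v_0\colon B\to f^{-1}(o)$ with
$$
H^1(v_0^*T_f)=0,\qquad H\cdot v_0\le2eg.
$$
If $g=0$, take a constant map. If $g>0$, compose a morphism $B\to\P^1$ of degree $2g$ with a very free curve of degree at most $e$. Then $v_0^*T_f$ is a direct sum of line bundles of degree at least $2g$.

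By Lemma \ref{lem:lines}, each $E_i$ has a lift $\tau_i\colon E_i\to Z^{\mathrm{sm}}$ of degree at most $a$, which sends the node to $v_0(b_i)$ and satisfies $H^1(\tau_i^*T_f(-1))=0$. These maps and $v_0$ glue to a lift $\tau\colon\cC_0\to Z^{\mathrm{sm}}$ with
$$
\deg\tau^*H\le ah+2eg.
$$
From the exact sequence
$$
0\to\bigoplus_i\tau_i^*T_f(-1)\to\tau^*T_f\to v_0^*T_f\to0
$$
we get $H^1(\cC_0,\tau^*T_f)=0$.

\emph{Step 3: deformation.} Apply Lemma \ref{lem:deform} to $\cC\times_{\P^m}Z^{\mathrm{sm}}\to\cC$, with $\Sigma$ empty. We obtain a connected \'etale neighborhood $T\to\bA^1$ of $0$ and a lift $\cC\times_{\bA^1}T\to Z$ which extends $\tau$. Let $\overline T$ be the smooth projective model of $T$. We view $\varepsilon$ as a non-constant function on $\overline T$. The lift defines a rational map
$$
\Phi\colon B\times\overline T\dashrightarrow Z,\qquad f\big(\Phi(b,t)\big)=u_{\varepsilon(t)}(b),
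$$
which has degree $\deg\tau^*H$ on $B\times\{t\}$ for general $t$.

\emph{Step 4: specialization.} Choose $t_1\in\overline T$ with $\varepsilon(t_1)=1$. Resolve $\Phi$ by blowing up points, and let $v\colon B\to Z$ be its restriction to the strict transform of $B\times\{t_1\}$. The map $(b,t)\mapsto u_{\varepsilon(t)}(b)$ is regular along $B\times\{t_1\}$, so $f\circ v=u_1=u$. The strict transform is a component of the fiber over $t_1$, and the pull-back of $H$ is nef. Therefore $H\cdot v\le\deg\tau^*H\le ah+2eg$.
\end{proof}

\subsection{Arbitrary bases}

\begin{proposition}[Existence of a small point]\label{prop:exist}
Let $M\subset\P^r$ be locally closed and reduced. Let $\cX\subset M\times\P^N$ be a closed subscheme which is smooth over $M$, with rationally connected fibers. Then there is a constant $C$ such that, for every curve $B$ and every $u\in M(K)$, some $x\in\cX_u(K)$ satisfies
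$$
h(x)\le C\big(h(u)+g\big).
$$
\end{proposition}

\begin{proof}
By noetherian induction we may assume that $M$ is integral, and it is enough to treat the $K$-points of one dense open subset. Let $m=\dim M$. If $m=0$ we take a constant point. Otherwise let $\nu\colon\overline M\to\P^m$ be a finite linear projection of the closure of $M$.

Let $\eta$ be the generic point of $M$. Let $Y$ be the Weil restriction of $\cX_\eta$ along the finite separable extension $k(M)/k(\P^m)$; see \cite[Section 7.6]{BLR}. It is a smooth projective variety over $k(\P^m)$. Geometrically it is the product of the conjugates of $\cX_\eta$, so it is rationally connected. It comes with a canonical $k(M)$-morphism $Y_{k(M)}\to\cX_\eta$.

By resolution of singularities, $Y$ is the generic fiber of a morphism $f\colon Z\to\P^m$ with $Z$ smooth and projective. Embed $Z$ by a very ample line bundle $H$, and let $U'$, $a$ and $e$ be as above. The canonical morphism spreads out to an $M^\circ$-morphism
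$$
\psi\colon M^\circ\times_{\P^m}Z\to\cX|_{M^\circ}
$$
over some dense open set $M^\circ\subset M\cap\nu^{-1}(U')$.

Let $u\in M^\circ(K)$. Then $h(\nu\circ u)=h(u)$, so Proposition \ref{prop:lift} gives a lift $v$ of $\nu\circ u$ with $h(v)\le a\,h(u)+2eg$. Put $x=\psi(u,v)\in\cX_u(K)$. By Lemma \ref{lem:height} we have $h(x)\le C'(h(u)+h(v))$, where $C'$ depends only on $\psi$.
\end{proof}

\section{Upper bounds for rational points}\label{S:upper}

\begin{theorem}[Weak approximation with linear height]\label{thm:family}
Let $M\subset\P^r$ be a locally closed reduced subscheme. Let $\cX\subset M\times\P^N$ be a closed subscheme which is smooth over $M$, with rationally connected fibers of dimension $n$. Then there is a constant $C$ with the following property.

Let $B$ be a curve of genus $g$, let $u\in M(K)$, let $D$ be an effective divisor supported on $u^{-1}(M)$, and let $\gamma\colon D\to\cX$ be a lift of $u|_D$. Then the points $x\in\cX_u(K)$ which agree with $\gamma$ on $D$ and satisfy
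$$
h(x)\le C\big(h(u)+g+\deg D\big)
$$
are Zariski dense in $\cX_u$.
\end{theorem}

\begin{proof}
Let $H$ denote the pull-back of $\O_{\P^N}(1)$, and let $e$ be given by Lemma \ref{lem:e}. Choose $(d_1,d_2)$ so that $\cX$ is cut out by forms of this bidegree. Let $C_0$ be the constant of Proposition \ref{prop:exist}. All these numbers depend only on the family.

By Proposition \ref{prop:exist}, there is a point $x_0\in\cX_u(K)$ with $h(x_0)\le C_0(h(u)+g)$. Apply Lemma \ref{lem:neron} to $x_0$. The resulting morphism $W\to B$ is as in Set-up \ref{setup}, with $B^\circ=u^{-1}(M)$. Now apply Proposition \ref{prop:free}, followed by Proposition \ref{prop:jets}. We get a point $x$ which agrees with $\gamma$ on $D$ and satisfies
$$
h(x)\le h(x_0)+e(n+1)\Big(2N\big(d_1h(u)+d_2h(x_0)\big)+2g\Big)+e(\deg D+2g).
$$
The right side is at most $C_1(h(u)+g+\deg D)$, where $C_1$ depends only on the family.

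We now prove density with $C=2C_1$. If $h(u)+g+\deg D=0$, then $u$ is constant, $D$ is empty, and the constant points are dense. Otherwise let $Y\subsetneq\cX_u$ be a closed subset, and let $\overline Y$ be its closure in $B^\circ\times_M\cX$. Choose a general point $b\in B^\circ$ and a point $p\in\cX_{u(b)}\setminus\overline Y$. Apply the previous paragraph to the divisor $D+b$, with $\gamma(b)=p$. The resulting point is not in $Y$, and its height is at most
$$
C_1\big(h(u)+g+\deg D+1\big)\le C\big(h(u)+g+\deg D\big). \qedhere
$$
\end{proof}

\begin{theorem}[Linear search bound]\label{thm:small}
For all positive integers $n$ and $d$ there is a constant $C=C(n,d)$ with the following property. Let $B$ be a curve of genus $g$, and let $X\subset\P^N_K$ be a rationally connected variety of dimension $n$ and degree $d$. Then the points $x\in X(K)$ such that
$$
h(x)\le C\Big(h(X)+\min\big\{g,\,h(X)^2\big\}\Big)
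$$
are Zariski dense in $X$.
\end{theorem}

\begin{proof}
\emph{Step 1: the bound $C(h(X)+g)$ for fixed $N$.} Consider the constructible set of Chow points of subvarieties of $\P^N$ of dimension $n$ and degree $d$. It is a finite union of locally closed subvarieties $M_j$ with the following property. There are a smooth projective family $\cX_j\to M_j$ and a morphism $\cX_j\to\P^N$ which maps each geometric fiber birationally onto the subvariety with the corresponding Chow point. To see this, resolve the singularities of the subvariety attached to the generic point of a stratum, spread out, and use noetherian induction.

The fibers of $\cX_j\to M_j$ are either all rationally connected, or none of them is. The Chow point $u$ of $X$ lies in $M_j(K)$ for some $j$ of the first kind, and $h(u)=h(X)$. Theorem \ref{thm:family} with $D=0$ gives a dense set of points of $(\cX_j)_u$ of height $O(h(X)+g)$. Their images are dense in $X$, and they satisfy a bound of the same form by Lemma \ref{lem:height}.

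\emph{Step 2: independence of $N$.} We may assume that $N>n+2$. A general linear projection defined over $k$ gives a finite birational morphism $\pi\colon X\to X'\subset\P^{n+1}_K$. The Chow form of $X'$ is obtained from that of $X$ by a $k$-linear substitution, so $h(X')\le h(X)$. By Step 1, the smooth points $x'\in X'(K)$ of height $O(h(X)+g)$ are dense. Each of them is the image of a unique $x\in X(K)$, since $\pi$ is an isomorphism over the smooth locus. We must bound $h(x)$.

Add one more $k$-linear form to those defining $\pi$. This gives a variety $X''\subset\P^{n+2}_K$ of degree $d$ with $h(X'')\le h(X)$, and a point $x''\in X''(K)$, the image of $x$. For a general choice of the new form, the $n+3$ forms have no common zero as sections of $x^*\O(1)$. Then $h(x'')=h(x)$. Moreover, $x''$ is the only geometric point of $X''$ over $x'$.

Consider the set of triples $(c,y',y'')$ in which $c$ is the Chow point of a subvariety of $\P^{n+2}$ of dimension $n$ and degree $d$ missing $(0:\dots:0:1)$, and $y''$ is the only point of that subvariety which projects to $y'\in\P^{n+1}$. This set is constructible, and $(c,y')$ determines $y''$. By Lemma \ref{lem:height},
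$$
h(x)=h(x'')\le C'\big(h(X'')+h(x')\big),
$$
where $C'$ depends only on $n$ and $d$. Hence the points of height at most $C_2(h(X)+g)$ are dense in $X$, for some $C_2=C_2(n,d)$.

\emph{Step 3: removing the genus.} The variety $X$ descends to a variety $X_0$ over the subfield $K_0\subset K$ generated over $k$ by the ratios of its Chow coordinates. If $K_0=k$, then the constant points are dense. Otherwise $K_0$ is the function field of a curve $B_0$ of some genus $g_0$. Put $\mu=[K:K_0]$ and $h_0=h(X_0)=h(X)/\mu\geq 1$. The Chow point maps $B_0$ birationally onto a projective curve of degree $h_0$, so $g_0\le h_0^2$.

Apply Step 2 to $X_0$. Heights are multiplied by $\mu$ when we pass from $K_0$ to $K$. So $X$ has a dense set of points of height at most
$$
\mu\, C_2(h_0+h_0^2)\le C_2\big(h(X)+h(X)^2\big).
$$
Together with Step 2, this proves the theorem with $C=C_2$.
\end{proof}

\section{Lower bounds for rational points}\label{S:lower}

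In this section $S$ is a smooth projective surface and $B\subset S$ is a smooth ample curve. We show that a small solution of a system of equations over $B$ extends to $S$. The first step is the following form of an argument from \cite{Laz}.

\begin{lemma}[Extension of functions of small degree]\label{lem:extend}
Let $\varphi\in k(B)$ have degree at most $t$, where $t<B^2/4$. Then there are a divisor $\Lambda$ on $S$ with $\Lambda\cdot B\le2t$, and sections $p,q\in H^0(S,\Lambda)$, such that $q|_B\ne0$ and $\varphi=(p/q)|_B$.
\end{lemma}

\begin{proof}
If $\varphi$ is constant, take $\Lambda=0$. Otherwise write $\varphi=s_1/s_0$, where $s_0$ and $s_1$ generate a line bundle $L$ on $B$ of degree $\deg\varphi$. The kernel $\cF$ of the surjection $\O_S^{\oplus2}\to L$ is locally free of rank two, with $c_1(\cF)=-B$ and $c_2(\cF)=\deg\varphi$.

By Bogomolov's inequality, a rank two bundle which is slope semistable for an ample class satisfies $c_1^2\le4c_2$ \cite[Theorem 3.4.1]{HL}. So $\cF$ is not semistable for $B$, and there is an exact sequence
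$$
0\to\O_S(-\Lambda)\to\cF\to\cI_\xi(\Lambda-B)\to0,\qquad\Lambda\cdot B<B^2/2,
$$
with $\xi$ a finite subscheme. The composite $\O_S(-\Lambda)\to\O_S^{\oplus2}$ is a non-zero pair $(p,-q)$ of sections of $\Lambda$ with $ps_0=qs_1$ on $B$. In particular $\Lambda\cdot B\ge0$.

Since $(\Lambda-B)\cdot B<0$, no non-zero section of $\Lambda$ vanishes on $B$. If $q|_B$ were zero, then $p|_B$ would be zero too, and so $p=q=0$. Hence $q|_B\neq0$ and $\varphi=(p/q)|_B$.

By the Hodge index theorem, $\Lambda^2\le(\Lambda\cdot B)^2/B^2\le(\Lambda\cdot B)/2$. Therefore
$$
t\ge c_2(\cF)=\Lambda\cdot B-\Lambda^2+\length(\xi)\ge(\Lambda\cdot B)/2. \qedhere
$$
\end{proof}

\begin{theorem}[Lower bound over curves on a surface]\label{thm:lower}
Let $A$ be a divisor on $S$, and let $N,d\ge1$. Let $\cX\subset S\times\P^N$ be the zero locus of some sections $F_j$ of $\O_S(A)\boxtimes\O(d)$. Assume that $\cX\to S$ has no rational section. Then every $k(B)$-point $x$ of $\cX\times_SB$ satisfies
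$$
h(x)\ge\min\left\{\frac{B^2}{4},\ \frac{B^2-A\cdot B}{2Nd}\right\}.
$$
\end{theorem}

\begin{proof}
Suppose that $t=h(x)$ is smaller than both numbers. After permuting the coordinates we have $x=(1:\varphi_1:\dots:\varphi_N)$, and each $\varphi_i$ has degree at most $t$. Write $\varphi_i=(p_i/q_i)|_B$ with $p_i,q_i\in H^0(S,\Lambda_i)$, as in Lemma \ref{lem:extend}. Put
$$
\Lambda=\sum_i\Lambda_i,\qquad P_0=\prod_iq_i,\qquad P_i=p_i\prod_{l\ne i}q_l.
$$
The $P_i$ are sections of $\Lambda$, we have $P_0\neq 0$, and $(P_0:\dots:P_N)$ restricts to $x$ on $B$. So each $F_j(P_0,\dots,P_N)$ is a section of $A+d\Lambda$ which vanishes on $B$. However,
$$
(A+d\Lambda-B)\cdot B\le A\cdot B+2Ndt-B^2<0.
$$
As $B$ is ample, all these sections are zero. Thus $(P_0:\dots:P_N)$ is a rational section of $\cX\to S$, which is a contradiction.
\end{proof}

\begin{corollary}[Conics without small points]\label{cor:conic}
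Let $B\subset\P^1\times\P^1$ be a smooth curve of bidegree $(\alpha,\beta)$ with $\alpha,\beta\ge1$, and let $s,t$ be the coordinate functions. Then the smooth conic $x_0^2+sx_1^2+tx_2^2=0$ over $K$ has height at most $\alpha+\beta$, and all its $K$-points have height at least $g/4$.
\end{corollary}

\begin{proof}
The coefficients $1,s,t$ are sections of $A=\O(1,1)$, which gives the first claim. The conic has no point over the rational function field $k(s,t)$. Indeed, for non-zero polynomials $x_i$, the leading monomials of $x_0^2$, $sx_1^2$ and $tx_2^2$ have distinct exponents modulo $2$, so they cannot cancel. Apply Theorem \ref{thm:lower} with $N=d=2$, $B^2=2\alpha\beta$ and $A\cdot B=\alpha+\beta$. We get
$$
h(x)\ge\frac{2\alpha\beta-\alpha-\beta}{8}\ge\frac{(\alpha-1)(\beta-1)}{4}=\frac g4. \qedhere
$$
\end{proof}

\section{Lifting curves along rationally connected fibrations}

To lift curves contained in the discriminant of a fibration, we use the following result of Hogadi and Xu.

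\begin{theorem}[\cite{HX}]\label{thm:HX}
Let $f\colon Z\to M$ be a proper surjective morphism of varieties in characteristic zero, with $M$ smooth and with rationally connected generic fiber. Then, for every scheme-theoretic point $\eta\in M$, the fiber $Z_\eta$ contains a rationally connected subvariety defined over $k(\eta)$.
\end{theorem}

\begin{corollary}[Degrees of lifts]\label{cor:lifting}
Let $f\colon Z\to M$ be a surjective morphism of embedded projective varieties, with $M$ smooth and with rationally connected generic fiber.
\begin{enumerate}
\item There is a constant $C$ such that every morphism $u\colon B\to M$ from a curve of genus $g$ has a lift $B\to Z$ of degree at most $C(\deg u+g)$.
\item Assume that $\dim M=2$. For a smooth curve $B\in|\O_M(\delta)|$, let $\ell(B)$ be the least degree of a lift of $B$. If $f$ has a rational section, then $\ell(B)=O(\delta)$. Otherwise there are $c_1,c_2>0$ such that $c_1\delta^2\le \ell(B)\le c_2\delta^2$ for all large $\delta$ and all such $B$.
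\end{enumerate}
\end{corollary}

\begin{proof}
(1) Let $\eta$ be the generic point of a closed subvariety $M'\subset M$. Take a rationally connected subvariety of $Z_\eta$, as in Theorem \ref{thm:HX}, resolve its singularities, and spread it out. We get a smooth projective family with rationally connected fibers over a dense open subset of $M'$, together with an $M$-morphism from this family to $Z$. By noetherian induction, finitely many such locally closed subsets cover $M$. The generic point of $B$ maps to one of them. Proposition \ref{prop:exist} and Lemma \ref{lem:height} now give the lift.

(2) The curve $B$ has degree $O(\delta)$ and genus $O(\delta^2)$, so (1) gives $\ell(B)\le c_2\delta^2$. A rational section of $f$ is defined outside a finite set. It therefore restricts to a lift of $B$, which has degree $O(\delta)$ by Lemma \ref{lem:height}.

If there is no rational section, embed $Z$ in $M\times\P^N$ as the graph of $f$, and apply Theorem \ref{thm:lower}. Here $B^2$ is a fixed positive multiple of $\delta^2$, while $A\cdot B=O(\delta)$. Hence $\ell(B)\ge c_1\delta^2$ for all large $\delta$.
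\end{proof}

\begin{thebibliography}{GHMS05}

\bibitem[BLR90]{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron Models}, Ergebnisse der Mathematik und ihrer Grenzgebiete (3) 21, Springer, 1990.

\bibitem[BDE12]{BDE} T. D. Browning, R. Dietmann and P. D. T. A. Elliott, \emph{Least zero of a cubic form}, Math. Ann. 352 (2012), 745--778.

\bibitem[Cas55]{Cas} J. W. S. Cassels, \emph{Bounds for the least solutions of homogeneous quadratic equations}, Proc. Cambridge Philos. Soc. 51 (1955), 262--264.

\bibitem[EJ10]{EJ} A.-S. Elsenhans and J. Jahnel, \emph{On the smallest point on a diagonal cubic surface}, Experiment. Math. 19 (2010), 181--193.

\bibitem[GHMS05]{GHMS} T. Graber, J. Harris, B. Mazur and J. Starr, \emph{Rational connectivity and sections of families over curves}, Ann. Sci. \'Ecole Norm. Sup. (4) 38 (2005), 671--692.

\bibitem[GHS03]{GHS} T. Graber, J. Harris and J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003), 57--67.

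\bibitem[HT06]{HT} B. Hassett and Y. Tschinkel, \emph{Weak approximation over function fields}, Invent. Math. 163 (2006), 171--190.

\bibitem[HX09]{HX} A. Hogadi and C. Xu, \emph{Degenerations of rationally connected varieties}, Trans. Amer. Math. Soc. 361 (2009), 3931--3949.

\bibitem[HN01]{HN} Y. I. Holla and M. S. Narasimhan, \emph{A generalisation of Nagata's theorem on ruled surfaces}, Compositio Math. 127 (2001), 321--332.

\bibitem[HL10]{HL} D. Huybrechts and M. Lehn, \emph{The Geometry of Moduli Spaces of Sheaves}, second edition, Cambridge University Press, 2010.

\bibitem[Kol96]{Kol} J. Koll\'ar, \emph{Rational Curves on Algebraic Varieties}, Ergebnisse der Mathematik und ihrer Grenzgebiete (3) 32, Springer, 1996.

\bibitem[KMM92]{KMM} J. Koll\'ar, Y. Miyaoka and S. Mori, \emph{Rationally connected varieties}, J. Algebraic Geom. 1 (1992), 429--448.

\bibitem[Lan52]{Lang} S. Lang, \emph{On quasi algebraic closure}, Ann. of Math. (2) 55 (1952), 373--390.

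\bibitem[Laz97]{Laz} R. Lazarsfeld, \emph{Lectures on linear series}, in: Complex Algebraic Geometry (Park City, 1993), IAS/Park City Math. Ser. 3, Amer. Math. Soc., 1997, 161--219.

\bibitem[LRT23]{LRT} B. Lehmann, E. Riedl and S. Tanimoto, \emph{Non-free sections of Fano fibrations}, arXiv:2301.01695.

\bibitem[Mas02]{Mas} D. W. Masser, \emph{Search bounds for Diophantine equations}, in: A Panorama of Number Theory or the View from Baker's Garden, Cambridge University Press, 2002, 247--259.

\bibitem[Nag70]{Nag} M. Nagata, \emph{On self-intersection number of a section on a ruled surface}, Nagoya Math. J. 37 (1970), 191--196.

\bibitem[Pre87]{Pre} A. Prestel, \emph{On the size of zeros of quadratic forms over rational function fields}, J. Reine Angew. Math. 378 (1987), 101--112.

\bibitem[RS09]{RS} M. Roth and J. Starr, \emph{Weak approximation and R-equivalence over function fields of curves}, preprint, 2009.

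\end{thebibliography}
\end{document}
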